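\documentclass{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{The twelfth moment of $\GL_2$ $L$-functions in the depth aspect}
\author{Claude}
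\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $q$ be a power of a fixed odd prime $p$. We prove that the twelfth moment of $L(1/2+it,\pi)$, taken over cusp forms on $\PGL_2$ of conductor $q$, is $O(q^{2+\epsilon})$. The same bound holds for the sixth moment of Rankin--Selberg $L$-functions and for the third moment of triple product $L$-functions, and each of the three estimates contains the Weyl bound. They follow from a Lindel\"of-on-average bound for the cube of a moment over forms with prescribed inertial class at $p$. The main tool is an inequality, sharp up to a logarithm, for products of functions on an arbitrary measure space acted on by $\PGL_2(\Q_p)$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Motivation and main results}

In 1978 Heath-Brown \cite{HB} showed that the twelfth moment of $\zeta(1/2+it)$ on $[0,T]$ is $O(T^{2+\epsilon})$. This single estimate gives the Weyl bound and also shows that values near the Weyl bound are very rare. Jutila \cite{Jut04} found the counterpart for Hecke--Maass forms of level one,
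\begin{equation}\label{eq:jutila}
\sum_{t_j\le T}L(1/2,u_j)^{12}\ll T^{4+\epsilon},
\end{equation}
and Humphries and Khan \cite{HK} treated the weight aspect. In the depth aspect, twelfth moments are known for Dirichlet $L$-functions by Mili\'cevi\'c and White \cite{MW}, with a recent improvement by Miao and Zhang \cite{MZ26}. To our knowledge no analogue of \eqref{eq:jutila} has appeared for cusp forms of growing level.

The proof of \eqref{eq:jutila} studies the fourth moment in short windows of the spectrum, cut out by the test function in the Kuznetsov formula. At a finite place the shortest windows are the families with a prescribed local component. Kuznetsov formulas for these were developed by Hu \cite{Hu24} and by Hu, Petrow and Young, and were put in terms of $p$-adic Bessel transforms by Di Scipio \cite{DS}, who names moments as an intended application. Using such formulas, Hu, Petrow and Young \cite{HPY} bounded the cubic moment and obtained $L(1/2,\pi)\ll_p q^{1/6+\epsilon}$ for conductor $q=p^n$. Their argument needs non-negativity, so it is confined to the central point. Together with the large sieve bound for the fourth moment, it gives $q^{7/3+\epsilon}$ for the twelfth moment. For conductor $p^3$, Yang \cite{Yang} has bounded the fourth moment in such families, and Miao and Zhang \cite{MZ25} have reached the Weyl exponent for certain triple products under the Ramanujan conjecture.

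In this paper we prove the depth aspect analogue of \eqref{eq:jutila}, with the exponent $2$ in place of $7/3$. It holds at every fixed point of the critical line, and it extends to $L$-functions of degrees four and eight.

\subsubsection{The families and the $L$-values}
Throughout, $p$ is an odd prime and $q=p^n$ with $n\ge4$. Let $\mathfrak{I}_n$ be the set of inertial classes of representations of $\PGL_2(\Q_p)$ of conductor exponent $n$. A class $\tau\in\mathfrak I_n$ consists of one of the following:
\begin{itemize}[itemsep=0em]
\item a supercuspidal representation and its unramified quadratic twist;
\item the principal series $\pi(\mu,\mu^{-1})$ with a given restriction $\mu|_{\Z_p^\times}$, of conductor exponent $n/2$.
\end{itemize}
Fix $T\ge1$. Let $\cF(\tau)$ be the set of cuspidal automorphic representations $\pi$ of $\PGL_2/\Q$ of conductor $q$, with $\pi_p\in\tau$, whose weight or spectral parameter is at most $T$ in absolute value. Put $\cF(q)=\bigcup_{\tau\in\mathfrak I_n}\cF(\tau)$.

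Fix also $t\in\R$ and cuspidal representations $\pi_1,\pi_2$ of $\PGL_2/\Q$ of level one, with $\pi_2$ generated by a Maass form. We write $\cL(\pi)$ for any one of the non-negative numbers
\[
\text{(i) } |L(1/2+it,\pi)|^4,\qquad
\text{(ii) } |L(1/2+it,\pi\times\pi_1)|^2,\qquad
\text{(iii) } L(1/2,\pi\times\pi_1\times\pi_2),
\]
and we set
\begin{equation}
M(\tau)=\sum_{\pi\in\cF(\tau)}\frac{\cL(\pi)}{L(1,\pi,\Ad)} .
\end{equation}
In statements about automorphic forms, implied constants may depend on $T,t,\pi_1,\pi_2$ and $\epsilon$. They depend on $p$ only where this is shown.

\subsubsection{Statement of the results}

\begin{theorem}[Moments over inertial classes]\label{thm:main}
Let $B=p^3(\log q)^6$ in cases \textup{(i)} and \textup{(ii)}, and let $B=1$ in case \textup{(iii)}. For every $V>0$ we have
\[
\#\{\tau\in\mathfrak I_n: M(\tau)\ge V\}\ll \frac{p^6B^3q^2}{V^3},
\qquad\text{and}\qquad
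\sum_{\tau\in\mathfrak I_n}M(\tau)^3\ll p^6B^3q^2\log q .
\]
\end{theorem}

For fixed $p$ there are about $q^{1/2}$ classes, and about $q^{1/2}$ forms in each. The exponent $2$ is therefore the one predicted by the Lindel\"of hypothesis.

\begin{corollary}[Twelfth moment]\label{cor:moments}
We have
\begin{align*}
\sum_{\pi\in\cF(q)}|L(1/2+it,\pi)|^{12}&\ll p^{15}q^{2+\epsilon},\\
\sum_{\pi\in\cF(q)}|L(1/2+it,\pi\times\pi_1)|^{6}&\ll p^{15}q^{2+\epsilon},\\
\sum_{\pi\in\cF(q)}L(1/2,\pi\times\pi_1\times\pi_2)^{3}&\ll p^{6}q^{2+\epsilon}.
\end{align*}
\end{corollary}

The three $L$-functions have conductors $q$, $q^2$ and $q^4$, so each summand satisfies the Weyl bound. For triple products this holds with no loss of $q^\epsilon$ beyond the adjoint $L$-value.

\begin{corollary}\label{cor:weyl}
Every $\pi\in\cF(q)$ satisfies
\[
L(1/2,\pi\times\pi_1\times\pi_2)\ll p^2q^{2/3}L(1,\pi,\Ad).
\]
Moreover, for $\delta>0$, all but $O_p(q^{12\delta+\epsilon})$ members of $\cF(q)$ satisfy $|L(1/2+it,\pi)|\le q^{1/6-\delta}$.
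\end{corollary}

We derive Theorem \ref{thm:main} from a statement that involves no arithmetic. Let $G=\PGL_2(\Q_p)$ act on a measure space $\Omega$, preserving the measure, so that $L^2(\Omega)$ is a separable continuous unitary representation. Let $P_\tau$ be the projector onto the part of $L^2(\Omega)$ belonging to the inertial class $\tau$.

Let $o$ be the vertex of the Bruhat--Tits tree fixed by $K=\PGL_2(\Z_p)$. A $K$-invariant measurable function $\varphi$ on $\Omega$ gives a function $\varphi_z=g\varphi$ for each vertex $z=go$. For a path $x=(x_0,\dots,x_l)$ of length $l\ge4$, with reversal $x^*$, define the following functions on $\Omega$:
\begin{equation}\label{def:F}
\partial\varphi(x)=\varphi_{x_0}-\frac1p\sum_{\substack{z\sim x_1\\ z\ne x_2}}\varphi_z,
\qquad
F_{\varphi_1,\varphi_2}(x)=\partial\varphi_1(x)\cdot\partial\varphi_2(x^*).
\end{equation}

\begin{theorem}[Products on the tree]\label{thm:tree}
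Let $\varphi_1,\varphi_2$ be $K$-invariant measurable functions on $\Omega$, and let $x$ be a path of length $n$. Suppose that
\[
\|F_{\varphi_1,\varphi_2}(x)\|_2^2\le B,\qquad \|F_{\varphi_i,\overline{\varphi_i}}(y)\|_2^2\le B\quad(i=1,2)
\]
for all paths $y$ of even length in $[4,n)$. Put $w(\tau)=\|P_\tau F_{\varphi_1,\varphi_2}(x)\|_2^2$. Then for all $V>0$
\[
\sum_{\tau:\,w(\tau)\ge V}w(\tau)^2\ll\frac{p^6B^3}{qV},
\qquad\text{and}\qquad
\sum_\tau w(\tau)^3\ll\frac{p^6B^3\log q}{q},
\]
with absolute implied constants.
\end{theorem}

If $\varphi_1,\varphi_2\in L^4(\Omega)$, one may take $B=16\max_i\|\varphi_i\|_4^4$. Since $w$ is supported on $O(q^{1/2})$ classes, H\"older's inequality gives $\sum w(\tau)^3\gg q^{-1}\|F_{\varphi_1,\varphi_2}(x)\|_2^6$. So for fixed $p$ the second bound is sharp up to the logarithm.

\begin{remark}[Related methods in the literature]
Two ideas in the proof are borrowed. The first is to expand an integral of four automorphic forms in two ways. It goes back to Bernstein and Reznikov \cite{BR} and Michel and Venkatesh \cite{MV}, and it is the period form of the reciprocity formula of Kuznetsov and Motohashi \cite{Mot}. It led to Weyl bounds for triple products in the spectral aspect in \cite{BJN} and \cite{Adve}. The second is to bound a mean square of short moments by recursion on the size of the family. This is Jutila's strategy in \cite{Jut04}.

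What we add is a way to run the recursion without computing any integral transform. We estimate the Hilbert--Schmidt norm of a whole matrix of four-fold integrals, using a rank bound on one side and Schur orthogonality on the other. The differences in \eqref{def:F} remove the non-tempered spectrum, and they make the integrals converge for Eisenstein series without regularisation.
\end{remark}

\begin{remark}[Limitations]
We do not go beyond the Weyl exponent for an individual form; any power saving in Corollary \ref{cor:moments} would do so. Because of the powers of $p$, the results are of interest for large $n$ and say nothing new for conductors such as $p^2$ or $p^5$. We do not treat $p=2$, where the proof of Lemma \ref{lem:sphere} fails as written.
\end{remark}

\subsection{Notation and conventions}
\subsubsection{Groups and matrices}
We write $n(b)=\begin{psmallmatrix}1&b\\&1\end{psmallmatrix}$, $n^-(c)=\begin{psmallmatrix}1&\\c&1\end{psmallmatrix}$ and $a(y)=\begin{psmallmatrix}y&\\&1\end{psmallmatrix}$. The subgroup $K_0(p^l)\subset K$ consists of the matrices with lower left entry in $p^l\Z_p$. Conductor exponents are denoted by $c(\cdot)$. A superscript $(p)$ on an $L$-function removes the Euler factor at $p$, and $L$-functions carry no gamma factors.

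\subsubsection{The tree}
Paths are oriented and do not backtrack, and $z\sim z'$ means that $z,z'$ are adjacent. The group $G$ is transitive on paths of a given length. The \emph{standard path} has vertices $[\Z_p\oplus p^i\Z_p]$ for $0\le i\le l$, and its stabiliser is $K_0(p^l)$.

For a vertex $b$, let $K_b$ be its stabiliser and let $K_b(j)$ be the subgroup fixing the ball of radius $j$ about $b$ pointwise. We abbreviate $K_o(j)$ to $K(j)$. On the standard path, for $j\ge1$,
\begin{equation}\label{eq:iwahori}
K_{x_i}(j)=n(p^{j-i}\Z_p)\,a(1+p^j\Z_p)\,n^-(p^{j+i}\Z_p).
\end{equation}

\subsubsection{Measure normalisations}
The Haar measure on $G$ gives $K$ volume one. Averages over compact groups and integrals over automorphic quotients use probability measures. For a matrix, $\|\cdot\|_{\mathrm{HS}}$ and $\|\cdot\|_{\mathrm{op}}$ are the Hilbert--Schmidt and operator norms.

\subsection{Structure of the paper}
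\begin{itemize}[itemsep=0em]
\item Section 2 recalls what we need about conductors, types, new vectors and Eisenstein series.
\item Section 3 proves two estimates for matrix coefficients of new vectors.
\item Section 4 combines them into a recursive inequality and proves Theorem \ref{thm:tree}.
\item Section 5 passes to $L$-functions and proves Theorem \ref{thm:main} and its corollaries.
\end{itemize}

\subsection*{Statement on AI usage}
The results and the text of this paper were produced by an AI system.

\section{Background theory}
\subsection{Representation theory}
\subsubsection{Conductors}
Let $\pi$ be an irreducible generic representation of $\GL_2(\Q_p)$ with central character $\omega$, and let $l\ge \max(1,c(\omega))$. By Casselman \cite{Cas}, the vectors on which integral invertible matrices $\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}$ with $p^l\mid c$ act by $\omega(d)$ form a space of dimension $\max(l-c(\pi)+1,0)$. It is spanned by diagonal translates of the newform.

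For $1\le m\le l$, let $U(l,m)$ be the subgroup of $K_0(p^l)$ on which $a\equiv d \bmod p^m$.

\begin{lemma}\label{lem:dimension}
Let $\pi$ be an irreducible generic representation of $G$ with $c(\pi)>2m$. Then
\[
\dim\pi^{U(l,m)}=(p-1)p^{m-1}\max(l-c(\pi)+1,0).
\]
In particular $\pi^{K(m)}=0$.
\end{lemma}

\begin{proof}
Decompose $\pi^{U(l,m)}$ under $K_0(p^l)$ into eigenspaces for the characters $\chi(a/d)$ with $c(\chi)\le m$. By Casselman's theorem for $\pi\otimes\chi^{-1}$, the $\chi$-eigenspace has dimension $\max(l-c(\pi\otimes\chi^{-1})+1,0)$.

Since $2c(\chi)<c(\pi)$, we have $c(\pi\otimes\chi^{-1})=c(\pi)$. For $\pi(\mu,\mu^{-1})$ and $\mu\mathrm{St}$ this is clear, as $c(\mu)>m$. For supercuspidal $\pi$ it is \cite[Proposition 3.4]{Tun}. The last assertion holds because $K(m)$ is conjugate to $U(2m,m)$.
\end{proof}

\subsubsection{Inertial classes and types}\label{sec:types}
As $p$ is odd, a representation of $G$ with $c(\pi)\ge3$ is either supercuspidal or a principal series $\pi(\mu,\mu^{-1})$ with $c(\mu^2)=c(\mu)=c(\pi)/2$. We use two standard facts.

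\begin{enumerate}[label=(T\arabic*)]
\item Let $l\ge 3$. All unitary members of a class $\tau\in\mathfrak I_l$ have the same restriction to $K$, up to unitary equivalence. Indeed, this restriction is unchanged by an unramified twist of a supercuspidal representation or of $\mu$.

\item Let $j\ge2$ and $\pi\in\tau\in\mathfrak I_{2j}$. Then $\rho_\tau=\pi^{K(j)}$ is an irreducible representation of $K$, and different classes $\tau$ give inequivalent $\rho_\tau$. For principal series, $\rho_\tau$ is induced from the character $\mu(a/d)$ of $K_0(p^j)$ and has dimension $(p+1)p^{j-1}$. For supercuspidal $\pi$ it has dimension $(p-1)p^{j-1}$, and $\pi$ is compactly induced from it. These are the types of \cite{Hen}; see also \cite[\S\S15, 19, 20]{BH}.
\end{enumerate}

\subsection{New vectors in unitary representations}\label{sec:new}
Let $\cH$ be a separable unitary representation of $G$. A \emph{new vector of length $l$} is a $G$-equivariant map $u$ from paths of length $l$ to $\cH$ such that
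\begin{equation}\label{def:new}
\sum_{x_0}u(x_0,\dots,x_l)=0,\qquad \sum_{x_l}u(x_0,\dots,x_l)=0 .
\end{equation}
Each sum runs over the $p$ choices of one endpoint, the other vertices being fixed. We put
\[
w_u(\tau)=\|P_\tau u(x)\|^2,
\]
which does not depend on $x$. The map $F_{\varphi_1,\varphi_2}$ of \eqref{def:F} is a new vector whenever its values lie in $L^2(\Omega)$.

Condition \eqref{def:new} says that $u(x)$ is orthogonal to every vector fixed by the stabiliser of a proper subpath of $x$. Let $l\ge3$. By Casselman's theorem, an irreducible unitary $\pi$ has a non-zero new vector of length $l$ exactly when it is generic with $c(\pi)=l$. The new vector is then unique up to scalars. Decomposing $\cH$ as a direct integral, we find that a new vector of length $l$ takes values in
\[
\cH_l:=\bigoplus_{\tau\in\mathfrak I_l}P_\tau\cH .
\]

\subsection{Lattices and Eisenstein series}\label{sec:lattices}
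Automorphic forms of level one are functions of a lattice $\Lambda\subset\R^2$ up to scaling. For a line $\ell$ spanned by a primitive vector $v\in\Lambda$, put
\[
h_\ell(\Lambda)=\operatorname{covol}(\Lambda)/|v|^2,\qquad h(\Lambda)=\max_\ell h_\ell(\Lambda)\ge\sqrt3/2 .
\]
At most one line has $h_\ell(\Lambda)>1$. The lattices with $h(\Lambda)\ge Y$ have measure $O(1/Y)$.

For even $\kappa$, the Eisenstein series of weight $\kappa$ is
\[
E_\kappa(\Lambda,s)=\zeta(2s)\sum_\ell h_\ell(\Lambda)^se^{i\kappa\theta_\ell}\qquad(\operatorname{Re}s>1),
\]
where $\theta_\ell$ is the angle of $\ell$. It continues holomorphically to $s\neq1$. The functions $E_\kappa(\cdot,1/2)$ are the weight vectors of the representation $1\boxplus1$, whose Hecke eigenvalues are given by the divisor function.

Let $\varphi$ be $E_\kappa(\cdot,1/2+it)$, or a cusp form of level one and fixed weight, or the conjugate of either. The Fourier expansion shows that whenever $h=h_\ell(\Lambda)\ge1/2$,
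\begin{equation}\label{eq:constant-term}
\varphi(\Lambda)=c_\varphi(\theta_\ell,h)+O_\varphi(h^{-2}),\qquad c_\varphi(\theta,h)\ll_\varphi h^{1/2}\log(4h).
\end{equation}
The constant term $c_\varphi$ depends on $(\Lambda,\ell)$ only through $\theta_\ell$ and $h$.

\section{Local estimates}
We need two facts about the inner products of a new vector along different paths. If the paths share their middle portion, each inertial class contributes a Gram matrix of small rank. If the paths are far apart, different classes do not interfere in mean square, and there is decay in the distance.

\subsection{A rank bound}
Fix a path $x$ of length $n$ and an integer $m$ with $1\le m<n/2$. Let $\cX$ be the set of paths $x'$ of length $n$ with $x'_i=x_i$ for $m\le i\le n-m$. It has $p^{2m}$ elements. The stabiliser $J$ of $(x_m,\dots,x_{n-m})$ acts transitively on it.

\begin{lemma}\label{lem:rank}
Let $u$ be a new vector of length $n$ and let $\tau\in\mathfrak I_n$. The positive semi-definite matrix
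\[
A_\tau=\big(\langle P_\tau u(x'),P_\tau u(x'')\rangle\big)_{x',x''\in\cX}
\]
has trace $p^{2m}w_u(\tau)$ and rank at most $p^m$. Consequently $\tr A_\tau^2\ge p^{3m}w_u(\tau)^2$.
\end{lemma}

\begin{proof}
The formula for the trace is clear. For unitary $\pi\in\tau$, let $v_\pi$ be a new vector of norm one. Then $v_\pi(x)$ spans the line fixed by the stabiliser of $x$, which is a subgroup of $J$. So the Gram matrix of $(v_\pi(x'))_{x'\in\cX}$ depends only on $\pi|_J$. Since $J$ fixes a vertex, (T1) shows that this matrix is the same for all unitary $\pi\in\tau$. By the direct integral decomposition, $A_\tau$ is $w_u(\tau)$ times this matrix.

It remains to bound the dimension of the span of $Jv_\pi(x)$. Take $x$ standard. Then $J$ is the image in $G$ of the unit group of the order
\[
\mathfrak O=\begin{pmatrix}\Z_p&p^{-m}\Z_p\\p^{n-m}\Z_p&\Z_p\end{pmatrix}.
\]
The normal subgroup $1+p^m\mathfrak O$ has image $U(n,m)$, which fixes $v_\pi(x)$. Hence the span lies in $\pi^{U(n,m)}$, whose dimension is less than $p^m$ by Lemma \ref{lem:dimension}. The last claim follows from $(\tr A_\tau)^2\le\operatorname{rank}(A_\tau)\tr A_\tau^2$.
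\end{proof}

\subsection{Mean square decay}
Fix $j\ge2$. For a vertex $b$, let $\Pi_b$ be the orthogonal projector of $\cH_{2j}$ onto its $K_b(j)$-fixed vectors.

\begin{lemma}\label{lem:sphere}
If $v\in\Pi_a\cH_{2j}$ and $r\ge1$, then
\[
\sum_{b:\,\operatorname{dist}(a,b)=r}\|\Pi_bv\|^2\le2\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Let $z\sim b$. The group $K_z(j)$ lies in $K_b(j-1)$ and normalises $K_b(j)$, so $\Pi_z$ and $\Pi_b$ commute. By \eqref{eq:iwahori}, the image of $K_z(j)$ in
\[
K_b(j-1)/K_b(j)\simeq\mathfrak{sl}_2(\mathbb F_p)
\]
is a nilpotent line. The $p+1$ neighbours of $b$ give the $p+1$ distinct nilpotent lines. These are the points of a smooth conic, so any three of them span $\mathfrak{sl}_2(\mathbb F_p)$.

The abelian group $\mathfrak{sl}_2(\mathbb F_p)$ acts on $\Pi_b\cH_{2j}$, and the trivial character does not occur, by Lemma \ref{lem:dimension}. Each character that occurs is thus trivial on at most two nilpotent lines. This gives
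\begin{equation}\label{eq:two}
\sum_{z\sim b}\|\Pi_zv'\|^2\le2\|v'\|^2\qquad(v'\in\Pi_b\cH_{2j}).
\end{equation}

Next, if $b$ lies on the path from $a$ to $z$, then
\begin{equation}\label{eq:convex}
\Pi_z\Pi_b\Pi_a=\Pi_z\Pi_a .
\end{equation}
This is a special case of a relation in \cite{MS}. To check it, take the path from $a$ to $z$ standard and factor $\Pi_b$ into three averages by \eqref{eq:iwahori}. The first is absorbed by $\Pi_z$, and the other two by $\Pi_a$.

Put $v_b=\Pi_bv$. Let $b\ne a$, and let $b^-$ be the neighbour of $b$ towards $a$. By \eqref{eq:convex} we have $v_b=\Pi_b\Pi_{b^-}v$, so $\Pi_{b^-}v_b=v_b$. For any other neighbour $z$ of $b$, \eqref{eq:convex} gives $\Pi_zv_b=v_z$. Applying \eqref{eq:two} to $v_b$ and removing the term $z=b^-$, we get
\[
\sum_{z\sim b,\ z\ne b^-}\|v_z\|^2\le\|v_b\|^2 .
\]
So the sum in the lemma is non-increasing for $r\ge1$. For $r=1$ the bound is \eqref{eq:two}.
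\end{proof}

\begin{proposition}\label{prop:decay}
Let $u_1,u_2$ be new vectors of length $2j$ in $\cH$, and let $a,b$ be vertices at distance $r\ge1$. The average of $|\langle u_1(y_1),u_2(y_2)\rangle|^2$, over all paths $y_1$ with midpoint $a$ and $y_2$ with midpoint $b$, is at most
\[
\frac{2}{(p^2-1)p^{r+j-2}}\sum_{\tau\in\mathfrak I_{2j}}w_{u_1}(\tau)w_{u_2}(\tau).
\]
\end{proposition}

\begin{proof}
By $G$-invariance we may instead fix $y_1$, and average over $b$ on the sphere of radius $r$ about $a$ and over $y_2$. Put $v=u_1(y_1)\in\Pi_a\cH_{2j}$.

For given $b$, the group $K_b$ is transitive on the paths $y_2$, and $u_2(y_2)\in\Pi_b\cH_{2j}$. By (T2), the spaces $P_\tau\Pi_b\cH_{2j}$ are isotypic for pairwise inequivalent representations $\rho_\tau$ of $K_b$. Schur orthogonality gives
\[
\int_{K_b}|\langle v,ku_2(y_2)\rangle|^2\,dk\le\sum_\tau\frac{\|\Pi_bP_\tau v\|^2\,w_{u_2}(\tau)}{\dim\rho_\tau}.
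\]
Here $\dim\rho_\tau\ge(p-1)p^{j-1}$. We average over the $(p+1)p^{r-1}$ vertices $b$ and apply Lemma \ref{lem:sphere} to each $P_\tau v$.
\end{proof}

\section{The recursive inequality}
Here is the idea. The inner product of $F_{\varphi_1,\varphi_2}$ along two overlapping paths is an integral of four functions, attached to the four tips of an H-shaped subtree. We may regroup it by pairing the two tips on the left and the two on the right. It then becomes an inner product of two shorter new vectors, separated by the crossbar of the H. Lemma \ref{lem:rank} bounds these integrals from below in the first grouping, and Proposition \ref{prop:decay} bounds them from above in the second.

\subsection{The four-fold integral}
Keep $x$, $m$ and $\cX$ as in Section 3.1. Assume the hypotheses of Theorem \ref{thm:tree}, and write $F=F_{\varphi_1,\varphi_2}$. For $\varphi\in\{\varphi_1,\varphi_2\}$ and $4\le 2j<n$, put
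\[
X_\varphi(j)=\sum_{\tau\in\mathfrak I_{2j}}\|P_\tau F_{\varphi,\overline\varphi}(y)\|_2^4\qquad(y\text{ of length }2j).
\]
Since $F_{\overline\varphi,\varphi}(y)=F_{\varphi,\overline\varphi}(y^*)$, we have $X_{\overline\varphi}=X_\varphi$.

We say that $x'\in\cX$ has \emph{type} $(i,j)$ if the vertices it shares with $x$ are exactly $x_i,\dots,x_{n-j}$. Thus $0\le i,j\le m$. Put $f(x')=\langle F(x'),F(x)\rangle$.

\begin{lemma}\label{lem:vanishing}
If $x'$ has type $(i,j)$ with $i\ne j$ and $\max(i,j)\ge2$, then $f(x')=0$.
\end{lemma}

\begin{proof}
By symmetry assume $i>j$. Take $x$ standard, so that it lies in the apartment of the diagonal torus. The vertices $x_0'$ and $x'_n$ are at distances $i$ and $j$ from this apartment.

The vertices at distance $i$ from the apartment that are attached at a given vertex are parametrised by $(\Z/p^i\Z)^\times$, and $a(\Z_p^\times)$ acts on them by multiplication. So $a(1+p^{i-1}\Z_p)$ fixes $x$ and $x'_1,\dots,x'_n$, and it permutes the $p$ choices of $x_0'$ transitively. Hence $f$ takes the same value on these $p$ paths. By \eqref{def:new}, the values sum to zero.
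\end{proof}

\begin{lemma}\label{lem:crossing}
For $2\le j\le m$ we have
\[
\sum_{x'\text{ of type }(j,j)}|f(x')|^2\le4p^{3j-n}\sqrt{X_{\varphi_1}(j)X_{\varphi_2}(j)} .
\]
\end{lemma}

\begin{proof}
Let $y_1$ be the path from $x_0'$ to $x_0$, and let $y_2$ be the path from $x_n$ to $x_n'$. Both have length $2j$. Their midpoints $a=x_j$ and $b=x_{n-j}$ are at distance $r=n-2j\ge1$.

Put $u_i=F_{\varphi_i,\overline{\varphi_i}}$. The function $\partial\varphi$ depends only on the first three vertices of a path, and $j\ge2$. Therefore $F(x')\overline{F(x)}=u_1(y_1)\overline{u_2(y_2)}$ as functions on $\Omega$. Integrating, we obtain
\begin{equation}\label{eq:crossing}
f(x')=\langle u_1(y_1),u_2(y_2)\rangle .
\end{equation}

The sum in the lemma is unchanged if $x$ is replaced by any of the $p^{2j}$ paths with the same vertices $x_j,\dots,x_{n-j}$. We average over these. The pair $(y_1,y_2)$ determines $(x,x')$, and there are $(p+1)p^{2j-1}$ paths of length $2j$ with a given midpoint. By positivity and Proposition \ref{prop:decay}, the sum is at most
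\[
\frac{\big((p+1)p^{2j-1}\big)^2}{p^{2j}}\cdot\frac{2}{(p^2-1)p^{r+j-2}}\sum_\tau w_{u_1}(\tau)w_{u_2}(\tau)
=\frac{2(p+1)}{p-1}\,p^{3j-n}\sum_\tau w_{u_1}(\tau)w_{u_2}(\tau).
\]
We finish by Cauchy--Schwarz, using $p\ge3$.
\end{proof}

\subsection{Classes of large mass}

\begin{proposition}\label{prop:recursion}
Under the hypotheses of Theorem \ref{thm:tree}, for $1\le m<n/2$,
\[
\sum_{\tau:\ w(\tau)\ge2p^{2-m}B}w(\tau)^2\le16\,p^{-n-m}\sum_{j=2}^mp^{3j}\sqrt{X_{\varphi_1}(j)X_{\varphi_2}(j)} .
\]
\end{proposition}

\begin{proof}
Let $A$ be the Gram matrix of $(F(x'))_{x'\in\cX}$, so that $A=\sum_\tau A_\tau$ in the notation of Lemma \ref{lem:rank}. Write $A=D+E$, where $D$ keeps the entries for which the two paths differ at most in their endpoints.

The matrix $D$ is block diagonal, and each block is the Gram matrix of $p^2$ vectors of squared norm at most $B$. Hence $\|D\|_{\mathrm{op}}\le p^2B$. All $p^{2m}$ rows of $E$ have the same norm, because $J$ is transitive on $\cX$. Lemmas \ref{lem:vanishing} and \ref{lem:crossing} therefore give
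\begin{equation}\label{eq:E}
\|E\|_{\mathrm{HS}}^2\le4p^{2m-n}\sum_{j=2}^mp^{3j}\sqrt{X_{\varphi_1}(j)X_{\varphi_2}(j)} .
\end{equation}

Let $S$ be the set of classes with $w(\tau)\ge2p^{2-m}B$, and put $A_S=\sum_{\tau\in S}A_\tau$. A product of two positive semi-definite matrices has non-negative trace. With Lemma \ref{lem:rank}, this gives
\begin{equation}\label{eq:lower}
\|A_S\|_{\mathrm{HS}}^2\ge\sum_{\tau\in S}\tr A_\tau^2\ge p^{3m}\sum_{\tau\in S}w(\tau)^2\ge2p^2B\tr A_S .
\end{equation}
For the same reason,
\[
\|A_S\|_{\mathrm{HS}}^2\le\tr(A_SA)\le p^2B\tr A_S+\|A_S\|_{\mathrm{HS}}\|E\|_{\mathrm{HS}} .
\]
By \eqref{eq:lower}, the first term on the right is at most $\frac12\|A_S\|_{\mathrm{HS}}^2$. It follows that $\|A_S\|_{\mathrm{HS}}\le2\|E\|_{\mathrm{HS}}$. Comparing \eqref{eq:E} with \eqref{eq:lower} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tree}}
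After multiplying $\varphi_1$ and $\varphi_2$ by $B^{-1/4}$, we may assume $B=1$. Put $C=144p^3$. We first show by induction on $k$ that
\begin{equation}\label{eq:induction}
X_\varphi(k)\le Cp^{-k}\qquad(\varphi\in\{\varphi_1,\varphi_2\},\ 4\le2k<n).
\end{equation}
Let $s$ be the integer with $36\le p^s<36p$. If $k\le s$, then $X_\varphi(k)\le1\le Cp^{-k}$.

If $k>s$, apply Proposition \ref{prop:recursion} to the pair $(\varphi,\overline\varphi)$, with length $2k$ in place of $n$ and with $m=k-s$. The total mass is at most $1$, so the classes of mass below $2p^{2-m}$ contribute at most $2p^{2-m}$ to $X_\varphi(k)$. Using the induction hypothesis and $\sum_{j\le m}p^{2j}\le\frac98p^{2m}$, we get
\[
X_\varphi(k)\le2p^{2-m}+18Cp^{m-2k}=\big(2p^{2+s}+18Cp^{-s}\big)p^{-k}\le Cp^{-k}.
\]
This proves \eqref{eq:induction}.

Now insert \eqref{eq:induction} into Proposition \ref{prop:recursion} for the pair $(\varphi_1,\varphi_2)$. We obtain
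\begin{equation}\label{eq:large}
\sum_{w(\tau)\ge2p^{2-m}}w(\tau)^2\le\frac{18Cp^m}{q}\qquad(1\le m<n/2).
\end{equation}
The largest allowed $m$ has $q^{1/2}/p\le p^m\le q^{1/2}$, and this choice shows that
\begin{equation}\label{eq:total}
\sum_\tau w(\tau)^2\ll p^3q^{-1/2}.
\end{equation}

Since $w\le1$, we may assume $V\le1$. Let $m$ be the least integer with $2p^{2-m}\le V$, so that $m\ge1$ and $p^m<2p^3/V$. If $m<n/2$, the first bound of the theorem follows from \eqref{eq:large}. Otherwise $q^{1/2}<2p^3/V$, and it follows from \eqref{eq:total}. Finally,
\[
\sum_\tau w(\tau)^3=\int_0^1\sum_{w(\tau)\ge V}w(\tau)^2\,dV\ll\frac1q+\int_{1/q}^1\frac{p^6}{qV}\,dV\ll\frac{p^6\log q}{q}. \qquad\qed
\]

\section{Moments of $L$-functions}
We now take
\[
\Omega=\PGL_2(\Q)\backslash\PGL_2(\mathbb A)\Big/\prod_{p'\ne p}\PGL_2(\Z_{p'}).
\]
We must check the hypothesis of Theorem \ref{thm:tree} when Eisenstein series are present, and then bound $M(\tau)$ in terms of $w(\tau)$.

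A point of $\Omega$ attaches to each vertex $z$ a lattice $\Lambda_z\subset\R^2$ up to scaling. The neighbours of $z$ correspond to the sublattices of index $p$, and $\varphi_z=\varphi(\Lambda_z)$ for a form $\varphi$ of level one. All the $\Lambda_z$ have the same rational lines. Each rational line $\ell$ determines an end of the tree. A step towards this end multiplies $h_\ell$ by $p$, and any other step divides $h_\ell$ by $p$.

\subsection{Square integrability}

\begin{lemma}\label{lem:L2}
If $\varphi_1$ and $\varphi_2$ satisfy \eqref{eq:constant-term} and $x$ has length $n\ge4$, then
\[
\|F_{\varphi_1,\varphi_2}(x)\|_2^2\ll_{\varphi_1,\varphi_2}p^3(\log q)^6 .
\]
\end{lemma}

\begin{proof}
Write $F=F_{\varphi_1,\varphi_2}(x)$. Let $H=h(\Lambda_{x_1})$ and $H'=h(\Lambda_{x_{n-1}})$ be attained on the lines $\ell$ and $\ell'$, which are unique almost everywhere. The neighbours of $x_1$ have height at most $pH$, and similarly for $x_{n-1}$. So
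\begin{equation}\label{eq:trivial}
|\partial\varphi_1(x)|^2\ll pH\log^2(4pH),\qquad|\partial\varphi_2(x^*)|^2\ll pH'\log^2(4pH').
\end{equation}

\medskip\noindent\textbf{Case 1: $\ell=\ell'$.}
Either the ray from $x_1$ to the end $\ell$ passes through $x_2$, or the ray from $x_{n-1}$ to $\ell$ passes through $x_{n-2}$. By symmetry assume the former. Then all $p$ vertices occurring in $\partial\varphi_1(x)$ have $h_\ell=H/p$.

If $H\ge p$, the constant terms in \eqref{eq:constant-term} cancel, and $\partial\varphi_1(x)\ll(p/H)^2$. With \eqref{eq:trivial} for $H<p$, this shows that $|\partial\varphi_1(x)|^2\ll p^2\log^2p$ for every $H$.

Where $H'\le q^2$ we get $|F|^2\ll p^3(\log q)^4H'$, whose integral over that region is $O(p^3(\log q)^5)$. Where $H'>q^2$ we use $H\ge p^{2-n}H'$, which gives $p/H\le H'^{-1/2}$ and hence $F\ll1$.

\medskip\noindent\textbf{Case 2: $\ell\ne\ell'$.}
If $H>q$, then $h_\ell(\Lambda_{x_{n-1}})>1$, which forces $\ell=\ell'$. So in this case $H\le q$, and likewise $H'\le q$. Then \eqref{eq:trivial} gives $|F|^2\ll p^2(\log q)^4HH'$.

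Fix $\Lambda=\Lambda_{x_1}$, scaled to have covolume one, and put $Q=p^{n-2}$. The lattice $\Lambda_{x_{n-1}}$ is uniformly distributed among the sublattices of $\Lambda$ with cyclic quotient of order $Q$. There are at least $Q$ of these.

If $H'\ge Y'$, then $\Lambda_{x_{n-1}}$ contains a vector $p^ev$, where $0\le e\le n-2$, the vector $v$ is primitive in $\Lambda$, $v\notin\ell$, and $|v|^2\le Q/(p^{2e}Y')$. Since $\ell$ contains a shortest vector of $\Lambda$, the number of $v\in\Lambda\smallsetminus\ell$ with $|v|\le R$ is $O(R^2)$ for all $R>0$. Each vector $p^ev$ lies in at most $2p^e$ of the sublattices. So, given $\Lambda$, the event that $H'\ge Y'$ and $\ell'\ne\ell$ has probability
\[
\ll\frac1Q\sum_{e\ge0}\frac{Q}{p^{2e}Y'}\,p^e\ll\frac1{Y'} .
\]
Thus the set where $\ell\ne\ell'$, $H\ge Y$ and $H'\ge Y'$ has measure $O(1/YY')$. Summing over dyadic $Y,Y'\le q$, we see that Case 2 contributes $O(p^2(\log q)^6)$.
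\end{proof}

\subsection{The periods}
In case (i) we put $\pi_1=1\boxplus1$, so that cases (i) and (ii) can be treated together. In these two cases let $\chi=|\cdot|^{it}$. In case (iii) write $\pi_{2,\infty}=\pi(\chi,\chi^{-1})$; here $\chi$ is unitary because $\pi_2$ has level one.

For $\pi\in\cF(q)$, let $W$ be the Kirillov function of the vector of lowest non-negative weight in $\pi_\infty$, with norm one in $L^2(\R^\times,d^\times y)$. For a vector $W_1$ in the Kirillov model of $\pi_{1,\infty}$, put
\begin{equation}\label{def:Z}
Z(W,W_1)=\int_{\R^\times}W(y)W_1(-y)\chi(y)|y|^{-1/2}\,d^\times y .
\end{equation}

\subsubsection{The archimedean place}

\begin{lemma}\label{lem:arch}
There is a finite set of weight vectors $W_1$, independent of $q$, such that $\max_{W_1}|Z(W,W_1)|\gg1$ for all $\pi\in\cF(q)$.
\end{lemma}

\begin{proof}
By \cite[Appendix 2]{Kim}, $\pi_\infty$ is one of finitely many discrete series, or it has a parity $\varepsilon\in\{0,1\}$ and a spectral parameter $\nu$ in the compact set $[0,T]\cup i[0,7/64]$. In the latter case $W$ is an absolute constant times
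\begin{equation}\label{eq:W}
(\cosh\pi\nu)^{1/2}\operatorname{sgn}(y)^\varepsilon|y|^{1/2}K_{i\nu}(2\pi|y|).
\end{equation}
The functions $W$ and $W_1$ are $O(|y|^{1/3})$ near zero and decay rapidly at infinity. The bound for $W_1$ is controlled by a Sobolev norm \cite[\S3.2.3]{MV}.

For fixed $W$, it follows that $Z(W,\cdot)$ is a continuous functional on the smooth vectors of $\pi_{1,\infty}$. It is non-zero, since the Kirillov model contains $C_c^\infty(\R^\times)$ \cite{JS}. So it is non-zero on some weight vector $W_1$. By \eqref{eq:W}, $Z(W,W_1)$ is continuous in $\nu$, and the lemma follows by compactness.
\end{proof}

Let $x$ be a path of length $n$. Let $\xi\in\pi$ be the unit vector that is new along $x$, spherical at the other primes, and of lowest non-negative weight at infinity. Let $\varphi_1\in\pi_1$ be the form of level one whose archimedean component is a vector $W_1$ from Lemma \ref{lem:arch}. Choose $\kappa$ so that the weights of $\xi$ and $\varphi_1$ add up to $-\kappa$.

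In cases (i) and (ii) take $\varphi_2=E_\kappa(\cdot,1/2+it)$. In case (iii) take for $\varphi_2$ a unit vector in $\pi_2$ of level one and weight $\kappa$. The pair $(\varphi_1,\varphi_2)$ ranges over a finite set $\mathcal P$ that does not depend on $q$.

\begin{proposition}\label{prop:period}
With these choices,
\[
\Big|\int_\Omega\xi\cdot F_{\varphi_1,\varphi_2}(x)\Big|^2\asymp\frac{\cL(\pi)}{q\,L(1,\pi,\Ad)}\,|Z(W,W_1)|^2 .
\]
\end{proposition}

\subsubsection{Proof in cases (i) and (ii)}
Write $E_z(s)=E_\kappa(\Lambda_z,s)$. The form $\xi$ is new and decays rapidly. So it is orthogonal to every function of moderate growth that is fixed by the stabiliser of a proper subpath of $x$. The period is therefore the value at $s=1/2+it$ of
\[
I(s)=\int_\Omega\xi\cdot(\varphi_1)_{x_0}\cdot\big(E_{x_n}(s)-p^{-s}E_{x_{n-1}}(s)\big).
\]

Let $\operatorname{Re}s$ be large. In the last factor, a line $\ell$ cancels unless the step from $x_{n-1}$ to $x_n$ points towards $\ell$. For the remaining lines, $h_\ell(\Lambda_{x_n})=q\,h_\ell(\Lambda_{x_0})$. The last factor is thus
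\[
\zeta^{(p)}(2s)\,q^s\sum_{\ell\text{ beyond }x_n}h_\ell(\Lambda_{x_0})^se^{i\kappa\theta_\ell}.
\]
The pairs $(\Lambda_{x_0},\Lambda_{x_n})$ are parametrised by $\Gamma_0(q)\backslash\SL_2(\R)$. The sum above is the Eisenstein series of $\Gamma_0(q)$ at the cusp $\infty$.

We have the Fourier expansion
\[
\xi(n(u)a(y))=\varrho\sum_{l\ne0}\frac{\lambda_\pi(|l|)}{|l|^{1/2}}W(ly)e^{2\pi ilu}.
\]
Because we use the probability measure, the Rankin--Selberg formula for $\|\xi\|_2$ gives $|\varrho|^2\asymp1/L(1,\pi,\Ad)$. The non-constant terms of $\varphi_1$ have the same shape, with $\lambda_{\pi_1}$ and $W_1$, and we normalise their leading constant to be $1$. Unfolding gives
\[
I(s)=\frac{3\varrho\,q^{s-1}}{\pi(1+1/p)}\;\zeta^{(p)}(2s)\sum_{l\ge1}\frac{\lambda_\pi(l)\lambda_{\pi_1}(l)}{l^s}\int_{\R^\times}W(y)W_1(-y)|y|^{s-1}d^\times y .
\]
As $n\ge2$, we have $\lambda_\pi(l)=0$ for $p\mid l$. So $\zeta^{(p)}(2s)$ times the Dirichlet series equals $L(s,\pi\times\pi_1)$. In case (i) this is $L(s,\pi)^2$. Continuing to $s=1/2+it$ proves the claim. \qed

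\subsubsection{Proof in case (iii)}
The forms $\xi$, $\partial\varphi_1(x)$ and $\partial\varphi_2(x^*)$ are pure tensors, spherical outside $\{p,\infty\}$. Ichino's formula \cite{Ich} gives
\[
\Big|\int_\Omega\xi\cdot F_{\varphi_1,\varphi_2}(x)\Big|^2\asymp\frac{L^{(p)}(1/2,\pi\times\pi_1\times\pi_2)}{L^{(p)}(1,\pi,\Ad)L^{(p)}(1,\pi_1,\Ad)L^{(p)}(1,\pi_2,\Ad)}\,I_\infty I_p ,
\]
where $I_v$ is the integral over $\PGL_2(\Q_v)$ of the product of the three local matrix coefficients. The triple product has trivial Euler factor at $p$, and the adjoint factors at $p$ are $\asymp1$ by \cite{Kim}.

By \cite[Lemma 3.4.2]{MV}, $I_\infty$ is a fixed positive multiple of $|Z(W,W_1)|^2$ when $\pi_\infty$ is tempered. In view of \eqref{eq:W}, both sides extend holomorphically in $\nu$ to $|\operatorname{Im}\nu|<1/6$. So the identity also holds for the complementary series that can occur.

It remains to show $I_p\asymp1/q$. An equivalent local integral was evaluated by Hu \cite{Hu17}; here is a short argument on the tree. Normalise the spherical vectors of $\pi_{1,p}$ and $\pi_{2,p}$ to have norm one, and let $\Phi_i(r)$ be their matrix coefficients at distance $r$. Let $v$ be a unit new vector of $\pi_p$. With local inner products,
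\[
I_p=\vol(K_0(q))\sum_{x'}\langle v(x'),v(x)\rangle\,\langle\partial\varphi_1(x'),\partial\varphi_1(x)\rangle\,\langle\partial\varphi_2(x'^*),\partial\varphi_2(x^*)\rangle ,
\]
where $x'$ runs over all paths of length $n$.

Call a vertex \emph{left} if the path to it from $x_1$ starts with a step to a vertex other than $x_2$. Define \emph{right} vertices in the same way from $x_{n-1}$ and $x_{n-2}$. A vertex $z$ that is not left is equidistant from the $p$ vertices occurring in $\partial\varphi_1(x)$. Hence $(\varphi_1)_z$ is orthogonal to $\partial\varphi_1(x)$, and similarly on the right.

So if $x'$ contributes to the sum, then $(x_1',\dots,x'_{n-1})$ extends to a path of length $n$ from a left vertex to a right vertex. This forces $x'_i=x_i$ for $1\le i\le n-1$. For such $x'$,
\[
\langle\partial\varphi_1(x'),\partial\varphi_1(x)\rangle=(1-\Phi_1(2))\big(\delta_{x_0'=x_0}-1/p\big),
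\]
and likewise for $\varphi_2$. By \eqref{def:new} for $v$, the terms involving $1/p$ sum to zero. Therefore
\[
I_p=\frac{(1-\Phi_1(2))(1-\Phi_2(2))}{(p+1)p^{n-1}},\qquad 1-\Phi_i(2)=1+\frac1p-\frac{\lambda_{\pi_i}(p)^2}{p+1}.
\]
Since $|\lambda_{\pi_i}(p)|\le p^{7/64}+p^{-7/64}$, we get $I_p\asymp1/q$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
For $(\varphi_1,\varphi_2)\in\mathcal P$, put $w_{\varphi_1,\varphi_2}(\tau)=\|P_\tau F_{\varphi_1,\varphi_2}(x)\|_2^2$. Each $\pi\in\cF(\tau)$ is self-dual. So the conjugates of the forms $\xi$, for $\pi\in\cF(\tau)$, are an orthonormal system in $P_\tau L^2(\Omega)$. Lemma \ref{lem:arch}, Proposition \ref{prop:period} and Bessel's inequality give
\begin{equation}\label{eq:M}
M(\tau)\ll q\sum_{(\varphi_1,\varphi_2)\in\mathcal P}w_{\varphi_1,\varphi_2}(\tau).
\end{equation}

Each pair in $\mathcal P$ satisfies the hypothesis of Theorem \ref{thm:tree} with a constant multiple of the stated $B$. In cases (i) and (ii) this is Lemma \ref{lem:L2}, applied to $(\varphi_1,\varphi_2)$ and to $(\varphi_i,\overline{\varphi_i})$. In case (iii) it holds because cusp forms are bounded.

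The bound for $\sum M(\tau)^3$ now follows from \eqref{eq:M} and the second estimate of Theorem \ref{thm:tree}. If $M(\tau)\ge V$, then $w_{\varphi_1,\varphi_2}(\tau)\gg V/q$ for some pair in $\mathcal P$. By the first estimate of Theorem \ref{thm:tree}, the number of such $\tau$ is $\ll p^6B^3q^{-1}(V/q)^{-3}$. \qed

\begin{proof}[Proof of Corollaries \ref{cor:moments} and \ref{cor:weyl}]
We have $L(1,\pi,\Ad)\ll q^\epsilon$, by Deligne's bound for holomorphic forms and by \cite{Iw} for Maass forms. By non-negativity,
\[
\sum_{\pi\in\cF(q)}\cL(\pi)^3\ll q^\epsilon\sum_{\tau\in\mathfrak I_n}M(\tau)^3 .
\]
This gives Corollary \ref{cor:moments}. Taking $V=M(\tau)$ in the first estimate of Theorem \ref{thm:main} gives $M(\tau)\ll p^2Bq^{2/3}$. In case (iii) this is the first claim of Corollary \ref{cor:weyl}. The second claim follows from the twelfth moment by Markov's inequality.
\end{proof}

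\end{document}
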